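# Stationary Jets and the Second Main Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Griffiths' conjectured Second Main Theorem, with the sharp coefficient and truncation at level one, for a class of entire curves in an arbitrary projective manifold with an arbitrary simple normal crossing divisor. The class consists of the Zariski dense Brody curves satisfying a logarithmic moment condition, and it contains all Zariski dense uniformly recurrent curves. The same inequality holds for translation invariant random curves under this condition. For random leaves of a foliation by curves, in any dimension and with any singularities, the condition is not needed. We show that a failure of the inequality produces a finite dimensional connection of positive degree along the curve. This degree is bounded by a mean residue, which vanishes by translation invariance.

## 0. Introduction

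In 1972 Griffiths [Gr72] asked whether the equidimensional defect relation persists for entire curves. In its truncated form (see [Vo11]) the problem is the following. Let $X$ be a complex projective manifold, $D$ a simple normal crossing divisor and $f:\mathbb C\to X$ a Zariski dense holomorphic map. Is it true that
$$T_{K_X+D}(r)\le \overline N_D(r)+o(T(r)) \tag{$*$}$$
outside a set of radii of finite measure? Here $T_L$ is the characteristic function of $f$ for the line bundle $L$, and $T$ is the one for an ample bundle. The function $\overline N_D$ counts each point of $f^{-1}(D)$ once. The inequality is a quantitative form of the logarithmic Green–Griffiths conjecture.

On surfaces, El Goul [EG03] combined logarithmic jet differentials with a logarithmic form of McQuillan's theorem on parabolic leaves [Mc98]. He deduced that the complement of a very generic plane curve of degree at least 15 is hyperbolic. The bound was lowered several times, down to 11 in [CHLX26]. Guo, Hou and Xie recently reached the optimal degree 5, proved the logarithmic Green–Griffiths–Lang conjecture for surfaces [GHX26a], and proved $(*)$ for surfaces [GHX26b].

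In higher dimension, the published results that we know concern special or generic pairs $(X,D)$. They cover hyperplanes, with truncation at the dimension [Ca33], semi-abelian varieties [NWY08], and generic hypersurfaces of large degree, with a smaller coefficient [HVX19]. See also [GHX26c] for the hyperbolicity of almost all hypersurfaces. The arithmetic analogue of $(*)$ has been announced in [OA26]; we do not use it.

Here the pair is arbitrary and the restriction bears on the curve. Let $\mathbb C\langle f\rangle$ be the field generated by all derivatives of the functions $x\circ f$, $x\in\mathbb C(X)$. We use the following terms.

- The curve $f$ is *Brody* if $\|f'\|$ is bounded.
- It is *uniformly recurrent* if the closure of its translates in $\mathrm{Hol}(\mathbb C,X)$ is compact and minimal.
- It is *tame* if for every $x\in\mathbb C\langle f\rangle$ there is $p>2$ such that
$$\int_{|z|<r}(\log^+|x|)^p=O(r^2). \tag{T}$$
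- A *stationary law* is an ergodic translation invariant probability measure on $\mathrm{Hol}(\mathbb C,X)$ for which $\|f'(0)\|^2$ is integrable.

**Main Theorem.** *Let $X$ be a projective manifold of any dimension and $D$ a simple normal crossing divisor, possibly empty. Let $L$ be $K_X+D$, or more generally an invertible subsheaf of some $\Omega^q_X(\log D)$. Then*
$$T_L(r)\le \overline N_D(r)+o(T(r))\qquad(r\to\infty)$$
*in each of the following cases:*

*(a) $f$ is Zariski dense and uniformly recurrent;*

*(b) $f$ is a Zariski dense tame Brody curve;*

*(c) $f$ is almost any curve of a stationary law carried by Zariski dense tame curves.*

For every smooth hypersurface of degree $d$ in $\mathbb P^n$, these curves thus satisfy $(d-n-1)T(r)\le\overline N_D(r)+o(T(r))$, with $T=T_{\mathcal O(1)}$. The theorem is sharp. Equality holds for $f=(\wp_1,\dots,\wp_n)$ in $(\mathbb P^1)^n$, with pairwise non-isogenous lattices, when $D$ consists of the fibres over the branch values.

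For leaves we can remove tameness. Call $f$ *diffuse* if, for every hypersurface $Y$, the upper density of $\{z:\mathrm{dist}(f(z),Y)<\epsilon\}$ tends to $0$ with $\epsilon$.

**Theorem on leaves.** *Let $\mathcal F$ be a singular holomorphic foliation by curves on $X$, not necessarily tangent to $D$. Then*
$$T_{K_X+D}(r)\le\overline N_D(r)+o(r^2)$$
*for every diffuse Brody curve tangent to $\mathcal F$. The same holds for almost every curve of a stationary law carried by Zariski dense curves tangent to $\mathcal F$.*

These results fall short of the full conjecture. They detect only the growth of order $r^2$ and give no uniform exceptional set. They say nothing about defects, since stationary curves have none.

We follow the two steps of [Mc98] and [EG03]: first find differential equations, then bound the degree of a conormal bundle by residues (see [Br99]). Both steps take place on the differential field of $f$, viewed as an adelic curve in the sense of [CM20]. No resolution of singularities of foliations is needed.

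Proposition 1.2.1 is a version of Demailly's Morse estimate [De11]. For surfaces it corresponds to [GHX26b, Proposition 2.3]. From that paper we borrow the use of the Casimir operator and of a finite list of frames; its authors credit [OA26] for the concentration of row degrees. Proposition 1.3.1 adapts the algebraicity arguments of Bogomolov–McQuillan [BM16] and Bost [Bo01]. The dynamical view of Brody curves comes from Gromov [Gro99] and Tsukamoto [Ts24].

Section 1 produces a finite dimensional connection. Section 2 bounds its degree, and Section 3 concludes.

## 1. Jets over a measured differential field

### 1.1. Background material

Let $k\subset\mathbb C$ be a countable algebraically closed field. Let $(K,\partial)$ be a finitely generated differential field over $k$, with $\partial k=0$ and $\partial\ne0$.

A *place* is a $k$-embedding of $K$ in a Laurent series field $\kappa((t))$ which transforms $\partial$ into $d/dt$ and whose order function $v$ is nontrivial. Its valuation ring $O_v\subset K$ is stable under $\partial$. If $v(x)\neq0$, then $x/\partial x$ has order one. We write $u$ for any element of order one.

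We fix a measure space $(V,\nu)$ of places with $\kappa=\mathbb C$. We assume that $v\mapsto v(x)$ is integrable for $x\in K^*$, and that
$$\int v(x)\,d\nu=0. \tag{1}$$
For a finite tuple $y$ in $K$, put $\psi_y(v)=\max(0,\max_i-v(y_i))$.

A *latticed space* is a finite dimensional $K$-space $E$ with $O_v$-submodules $E_v$ spanning $E$. Subspaces, quotients and tensor powers inherit such a structure. For $s\ne0$ put
$$\mathrm{ord}_v s=\sup\{m:s\in u^mE_v\}\in\mathbb Z\cup\{\infty\}.$$
In all our examples these orders are measurable, because $K$ is countable, and their negative parts are integrable. For a generator $s$ of $\det E$ we set
$$\deg E=\int\mathrm{ord}_v s\,d\nu\in(-\infty,+\infty].$$
The *slope* is $\deg E/\dim E$. A linear map is *integral* if it respects the submodules. The following facts are immediate on exhausting $E_v$ by finitely generated modules.

- The degree is additive in short exact sequences.
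- An integral bijection $E\to E'$ gives $\deg E\le\deg E'$.
- If $\deg E<\infty$, then $E_v$ is finitely generated for almost every $v$.
- The degrees of the quotients of $E$ are bounded below, since each quotient has a basis extracted from a fixed basis of $E$.

We need the tensor product theorem for proper adelic curves of characteristic zero, in the case without archimedean places. We state it in dual form.

**1.1.1. Theorem** ([CM20, Chapter 5]). *If all nonzero subspaces of $E$ have slope at most $\mu<\infty$, then all nonzero subspaces of $E^{\otimes\ell}$ have slope at most $\ell\mu$.*

Let $\Omega=\Omega_{K/k}$, and let $M_v=O_v\,dO_v\subset\Omega$. A finite dimensional subquotient $U/U'$ of $\Omega$ is latticed by the images of $M_v\cap U$. The Lie derivative
$$\partial(a\,dx)=\partial a\,dx+a\,d\partial x$$
preserves $M_v$. Put $U^{(i)}=U+\partial U+\dots+\partial^iU$. Then
$$\partial^i:U\longrightarrow U^{(i)}/U^{(i-1)}\quad\text{is a $K$-linear integral surjection.} \tag{2}$$

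**1.1.2. Lemma.** *Let $k\subset F\subset K$ be a subfield which contains an element of order one, or on which $v$ is trivial. Then $M_v\cap K\,dF=O_v\,d(O_v\cap F)$.*

*Proof.* By Néron desingularization [BLR90, §3.6], $O_v$ is a filtered direct limit of smooth algebras over $O'=O_v\cap F$. In the trivial case, apply it to $F[u]_{(u)}\subset O_v$. Hence $\Omega_{O_v/O'}$ is torsion free and equals $M_v/O_v\,dO'$. ∎

### 1.2. Degree of the highest derivatives

Let $H\subset K$ be a finitely generated differential subfield. Let $H_j$ be the field generated over $k$ by the derivatives of order at most $j$ of fixed generators. Put
$$\Omega_j=K\,dH_j,\qquad Q_j=\Omega_j/\Omega_{j-1}.$$
The maps $\partial:Q_j\to Q_{j+1}$ are integral surjections. So there is $j_0\ge1$ such that they are bijective for $j\ge j_0$. The common dimension $e$ is the differential transcendence degree of $H$.

**1.2.1. Proposition.** *For $j\ge j_0$ we have $\deg Q_j\le0$.*

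*Proof.* Suppose that $\deg Q_j>0$. In particular $e\ge1$.

*Step 1: a finite list of frames.* Identify the spaces $Q_i$, $i\ge j$, by means of $\partial$. A *frame* is an $e$-tuple $z$ in some $H_i$ whose differentials form a basis of $Q_i$. Fix a frame $x$, and define $J_z$ by
$$dx_1\wedge\dots\wedge dx_e=J_z\,dz_1\wedge\dots\wedge dz_e\quad\text{in }\det Q_i.$$
For each $v$, Lemma 1.1.2 applies to $H_i$ when $i$ is large. Therefore
$$\deg Q_j\le\int\sup\{v(J_z):z\subset O_v\}\,d\nu.$$
One of the frames $(x_1^{\pm1},\dots,x_e^{\pm1})$ lies in $O_v$. By monotone convergence, there are a finite set $\mathcal Z$ of frames and a measurable choice $z(v)\in\mathcal Z$ such that
$$z(v)\subset O_v,\qquad c:=\int v(J_{z(v)})\,d\nu>0.$$
Replacing a frame by its derivative preserves $J_z$ and integrality. We may thus assume that $x$ and all $z\in\mathcal Z$ are frames of the same field $F=H_i$.

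Adjoin indeterminates $\tau_0,\tau_1,\dots$, and define a derivation $\delta$ by $\delta|_K=\tau_0\partial$ and $\delta\tau_l=\tau_{l+1}$. It preserves $O_v[\tau]$. To a frame $z$ attach the vector
$$\zeta=(\zeta_0,\dots,\zeta_e)=(\tau_0,\delta z_1,\dots,\delta z_e).$$
The $\delta^l\zeta_a$, $l\ge0$, are algebraically independent over $F$, because the $\partial^lz_a$, $l\ge1$, are.

The field $F$ is algebraic over $H_{i-1}(z)$, and $\partial H_{i-1}\subset F$. Hence $\delta y=\sum_aD_a(y)\zeta_a$ for $y\in F$, with derivations $D_a$ of $F$. If $\xi$ is the vector attached to $x$, then $\xi=g_z\zeta$, where $g_z\in GL_{e+1}(F)$ and $\det g_z=J_z$.

Choose a finitely generated ring $A=k[y]$, with fraction field $F$, which contains the entries of all $g_z^{\pm1}$ and is stable under all the $D_a$. Let $A_t$ be the span of the monomials of degree at most $t$ in $y$. Then $\dim A_t\asymp(1+t)^d$, where $d=\operatorname{trdeg}F\ge1$. The constants $C$ below do not depend on the parameters $N,m,B$.

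*Step 2: balanced polynomials.* Let $\mathcal P$ be the $k$-space of polynomials of weight $m$ in variables $X_{a,l}$, where $0\le a\le e$, $1\le l\le N$, and $X_{a,l}$ has weight $l$. Put
$$\lambda=\frac m{(e+1)N},\qquad h=1+\frac12+\dots+\frac1N.$$
For a monomial, let $d_a$ be its degree in the row $X_{a,\bullet}$. We claim that, averaging over monomials,
$$\limsup_{m\to\infty}\ \operatorname{mean}\,|d_a/\lambda-h|^p\le C_p\qquad(p\ge2). \tag{3}$$

Indeed, the weighted exponents divided by $m$ become uniformly distributed on the simplex. Let $\mathbf e_{a,l}$ be independent exponential variables of mean one, with arithmetic mean $\bar{\mathbf e}$. Then $d_a/\lambda-h$ converges in law to $Z/\bar{\mathbf e}$, where
$$Z=\sum_l(\mathbf e_{a,l}-\bar{\mathbf e})/l.$$
This ratio is independent of $\bar{\mathbf e}$, and $\mathbb E\bar{\mathbf e}^p\ge1$. So its $p$-th absolute moment is at most $\mathbb E|Z|^p$. Now $Z$ is a combination of the variables $\mathbf e_{b,l}-1$ whose squared coefficients sum to at most $\pi^2/6$. The Marcinkiewicz–Zygmund inequality gives (3).

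The group $GL_{e+1}$ acts on $\mathcal P$ through the index $a$. Consider an irreducible component of highest weight $(l_a)$, and let $\bar l$ be the mean of the $l_a$. The Casimir operator of $\mathfrak{sl}_{e+1}$ acts on it by a scalar $\gamma\ge\sum(l_a-\bar l)^2$. The trace form of the component is proportional to the standard one. So the average of $\sum(d_a-\bar l)^2$ over its weights is $\gamma e/((e+1)^2-1)=\gamma/(e+2)$. Consequently
$$\operatorname{mean}\sum_a(d_a-\lambda h)^2\ \ge\ \frac1{e+2}\sum_a(l_a-\lambda h)^2$$
on this component.

Let $\mathcal P'$ be the sum of the components with $|l_a-\lambda h|\le B\lambda$ for all $a$. By (3) and Markov's inequality, $\dim\mathcal P'\ge\frac12\dim\mathcal P$ for large $m$, once $B$ exceeds a constant independent of $N$. Put $b=\lfloor\lambda(h-B)\rfloor$. Then $\mathcal P'\otimes\det^{-b}$ is a polynomial representation of degree at most $CB\lambda$.

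*Step 3: the auxiliary polynomial.* For $\Phi\in A_{B\lambda}\otimes\mathcal P'$, let $\Phi(\xi)$ be its value at $X_{a,l}=\delta^{l-1}\xi_a$. By Leibniz' rule, $g_z^{-1}\delta^{l-1}\xi$ equals $\delta^{l-1}\zeta$ plus terms of the same weight having $1+t$ factors, $t\ge1$, with coefficients in $A_{Ct}$. Hence
$$\Phi(\xi)=J_z^{\,b}\,\Phi_z(\zeta),\qquad\Phi_z\in A\otimes\mathcal P.$$
Write the total degree of a monomial as $\lambda((e+1)h+w)$. The monomials occurring in $\mathcal P'$ have $w\ge-(e+1)B$. So the coefficient of a monomial in $\Phi_z$ belongs to $A_{C\lambda(B+|w|)}$.

We require that this coefficient vanish whenever $w>B$ and $z\in\mathcal Z$. By (3), the number of $k$-linear conditions is at most
$$C\lambda^d\dim\mathcal P\cdot\operatorname{mean}|w|^d\le C\lambda^d\dim\mathcal P.$$
The number of unknowns is at least $C^{-1}B^d\lambda^d\dim\mathcal P$. We fix $B$, independently of $N$, so large that a solution $\Phi\ne0$ exists for all large $m$.

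Then $\Phi(\xi)$ is a nonzero element of $K[\tau]$. Using the frame $z(v)$, we see that each of its coefficients has order at least $b\,v(J_{z(v)})-CB\lambda\psi_y(v)$. Apply (1) to a nonzero coefficient, divide by $\lambda$ and let $m\to\infty$. We get
$$(h-B)\,c\le CB\int\psi_y\,d\nu.$$
This is false for large $N$. ∎

### 1.3. Algebraic integrability

Proposition 1.2.1 bounds only a determinant, in which negative directions could hide positive ones. We now remove the negative directions.

Fix $\varepsilon>0$. Call a finite dimensional subspace of $\Omega$ *good* if all its nonzero quotients have slope at least $-\varepsilon$. This property passes to integral surjective images and to extensions. So sums of good subspaces are good, and by (2) their union $\Omega^+$ is a $\partial$-stable subspace.

We claim that
$$\deg E\le-\varepsilon\dim E\quad\text{for every finite dimensional }E\subset\overline\Omega:=\Omega/\Omega^+. \tag{4}$$
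Otherwise, monotone convergence gives a good $U$ and a subspace $\widetilde E$, with $\widetilde E\cap\Omega^+=0$, such that $(\widetilde E+U)/U$ has slope greater than $-\varepsilon$. Take $\widetilde E$ of minimal dimension for this $U$. Then all nonzero quotients of $(\widetilde E+U)/U$ have slope greater than $-\varepsilon$. So $\widetilde E+U$ is good, which is absurd.

By (4), for almost every $v$ all the modules $E_v$ are finitely generated. The image $\overline M_v$ of $M_v$ in $\overline\Omega$ is then an increasing union of such modules, each a direct summand of the next. In particular every $E_v$ is a direct summand of $\overline M_v$.

**1.3.1. Proposition.** *The differential subfield $H=\{x\in K:dx\in\Omega^+\}$ satisfies $\Omega^+=K\,dH$.*

*Proof.* Let $U$ be good. The exterior derivative induces a $K$-linear integral map $U\to\Lambda^2E$, for some finite dimensional $E\subset\overline\Omega$. A nonzero image would have slope at least $-\varepsilon$. By (4) and Theorem 1.1.1 it would have slope at most $-2\varepsilon$. Hence $d\Omega^+$ vanishes in $\Lambda^2\overline\Omega$.

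Let $x=(x_1,\dots,x_n)$ be any tuple in $K$, and let $E\subset\overline\Omega$ be the span of its differentials. Say that $dx_1,\dots,dx_s$ is a basis of $E$. It suffices to prove that
$$d:=\operatorname{trdeg}_HH(x)\le s.$$
Indeed, the $dx_i$ then satisfy the same linear relations modulo $K\,dH$ as modulo $\Omega^+$.

Let $F$ be the field of those $z\in K$ whose differential has its class in $E$. Write $dz\equiv\sum_{i\le s}\partial_i(z)\,dx_i$. By the first paragraph, $\sum d(\partial_iz)\wedge dx_i\equiv0$. So the $\partial_i$ are commuting derivations of $F$, and their field of constants is $H$. By the Wronskian criterion, Taylor expansion induces an injective $K$-linear map
$$\mathcal T:K\otimes_HF\longrightarrow K[[T_1,\dots,T_s]].$$

Let $G$ be the image of $K[X]_{\le m}$ under $X^\alpha\mapsto\mathcal T(x^\alpha)$. Then $\dim G\ge\binom{m+d}d$. We lattice $G$ by the images of $u^{m\psi_x(v)}O_v[X]_{\le m}$, so that
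$$\deg G\ge-m\dim G\int\psi_x\,d\nu.$$
Filter $G$ by the order of vanishing. Taking leading forms embeds the graded piece $G_\ell$ in $\mathrm{Sym}^\ell E\subset E^{\otimes\ell}$.

This embedding is integral at almost every $v$. To see it, choose $x_0\in\{1,x_1,\dots,x_n\}$ of order $-\psi_x(v)$. Up to the factor $(\mathcal T(x_0)/x_0)^m$, whose constant term is one, an integral element of $G$ has the form $\sum c_\alpha\mathcal T(z_\alpha)$ with $c_\alpha\in O_v$ and $z_\alpha\in O_v\cap F$. Suppose that it vanishes to order $\ell$. The value of its leading form on derivations $D_1,\dots,D_\ell$ of $K$ which kill $\Omega^+$ is
$$\frac1{\ell!}\sum c_\alpha\,D_1\cdots D_\ell\,z_\alpha.$$
If the $D_i$ lie in $\mathrm{Hom}(\overline M_v,O_v)$, they preserve $O_v$, so this value lies in $O_v$. Since $E_v$ is a direct summand of $\overline M_v$, the leading form lies in $E_v^{\otimes\ell}$.

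Now (4) and Theorem 1.1.1 give $\deg G\le-\varepsilon\sum\ell\dim G_\ell$. Thus at least half of $\dim G$ comes from orders $\ell\le Cm$. This yields $\dim G=O(m^s)$, whence $d\le s$. ∎

### 1.4. Existence of the connection

**1.4.1. Theorem.** *If some finite dimensional subspace of $\Omega$ has positive degree, then so does some finite dimensional $\partial$-stable subspace.*

*Proof.* Let $W$ have positive degree and minimal dimension, and fix a real number $0<c\le\deg W$. All nonzero quotients of $W$ have degree at least $c$. By (2), so do all nonzero $W^{(i)}/W^{(i-1)}$. We are done if the sequence $W^{(i)}$ stabilizes.

Suppose that it increases strictly. Choose $\varepsilon$ with $\varepsilon e_K<c$, where $e_K$ is the differential transcendence degree of $K$. Let $H$ be given by Proposition 1.3.1. It is a finitely generated differential field [Ko73, II.11], of differential transcendence degree $e\le e_K$. We use the notation of 1.2 for $H$.

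Since $W$ is good, we can find a good $U$ and an integer $j_1$ with $W+\Omega_{j_0}\subset U\subset\Omega_{j_1}$. Then $U^{(i)}$ is good, and
$$\Omega_{j_0+i}\subset U^{(i)}\subset\Omega_{j_1+i}.$$

The sequence $W^{(l)}+\Omega_{j_0}$ fails to increase at most $\dim\Omega_{j_0}$ times. Each increase contributes at least $c$ to the degree. The quotient $U^{(i)}/(W^{(i)}+\Omega_{j_0})$ has degree at least $-\varepsilon\dim\Omega_{j_1+i}$. Therefore
$$\deg\big(U^{(i)}/\Omega_{j_0}\big)\ge(c-\varepsilon e)\,i-O(1).$$

On the other hand, filter the same space by the $\Omega_j$. The graded pieces are $Q_{j_0+1},\dots,Q_{j_0+i}$, followed by $j_1-j_0$ spaces which inject integrally into some $Q_j$. The former have nonpositive degree by Proposition 1.2.1. The latter have degree bounded above independently of $i$. Indeed $\deg Q_j\le0$, and the quotients of $Q_j$ are integral images of $Q_{j_0}$. This contradicts the lower bound. ∎

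## 2. The connection along a stationary curve

### 2.1. Singular points

Let $P\subset\Omega$ be a finite dimensional $\partial$-stable subspace and $\theta$ a generator of $\det P$. Define $\eta\in K$ by
$$\partial\theta=\eta\,\theta.$$
When $P$ is the conormal space of a foliation, $\eta$ is the Bott connection form. We show that, outside a null set of places, its singularities are only apparent.

By the primitive element theorem [Po15], $K=k\langle x_1,\dots,x_e,y\rangle$, where $x$ is a differential transcendence basis. Let $K_j$ be generated by the derivatives of order at most $j$ of $x,y$. Recall that a discrete valuation of $K_j$ is *divisorial* if its residue field has transcendence degree $\operatorname{trdeg}K_j-1$.

**2.1.1. Lemma.** *Almost every $v$ has the following property. For any finite subset of $K$ and any order of approximation, there is a place $w$ such that:*

- *the expansions at $w$ and at $v$ of the given elements agree to that order;*
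- *the restriction of $w$ to $K_j$ is divisorial for all large $j$.*

*Proof.* We use Hurwitz' recursion for series solutions (see [DL84]). Let $\Phi$ be an irreducible differential polynomial vanishing at $(x,y)$, of minimal order in $y$. Its separant $S$ does not vanish at $(x,y)$, and the ideal of relations of $(x,y)$ is $[\Phi]:S^\infty$.

*The generic place of a type.* Expand $x,y$ at $v$, and put $\vartheta=t\,d/dt$. The linearization of $\Phi$ in $y$ has the form $t^c(I(\vartheta)+O(t))$, with a nonzero polynomial $I$. Let $N$ be large, in particular larger than the integer roots of $I$. Let $x^0$ and $y^0$ be the truncations of $x$ after $t^{2N}$ and of $y$ after $t^N$. Let $b$ be the tuple of their coefficients. Then
$$\Phi(x^0+t^{2N}\xi,\ y^0+t^N\zeta)=t^{N+c}\big(I(\vartheta+N)\zeta-t\,\Psi(t,\vartheta^\bullet\xi,\vartheta^\bullet\zeta)\big),$$
where $I$ and $\Psi$ are polynomials over $k[b]$. Indeed, terms involving $\xi$, or nonlinear in $\zeta$, have order at least $2N-O(1)$. The term independent of $\xi,\zeta$ has the stated order because the true tails, which lie in $t\mathbb C[[t]]$, solve the equation.

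We call $N$, together with $(x^0,y^0)$ up to $k$-isomorphism of $k(b)$, a *type* of $v$. There are countably many types in all.

Give the series $\xi_a=\sum_{i\ge1}\xi_{a,i}t^i$ indeterminate coefficients. Define $\zeta=\sum_{i\ge1}\zeta_it^i$ by
$$I(N+i)\,\zeta_i=[t^{i-1}]\Psi.$$
Every place $v'$ having this type is a specialization of the resulting solution. So this solution does not annihilate $S$, and its ideal of relations is exactly $[\Phi]:S^\infty$. For $N$ large it defines a place $w$ approximating $v$ as required. Moreover $v'(\sigma)\ge w(\sigma)$ for every differential polynomial $\sigma$ in $x,y$.

It remains to prove the following. If some $K_j$ contains an element of $w$-order one and $w|_{K_j}$ is not divisorial, then the places of this type form a null set.

*The count.* Let $d=\operatorname{trdeg}K_j$, and let $z$ be the tuple of generators of $K_j$. The residue field $\mathfrak r$ of $w|_{K_j}$ has transcendence degree at most $d-2$. Hence all leading coefficients of elements of $K_j$ lie in one field
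$$\kappa_1=k(b)(\xi_{a,i}:i\le i_0),$$
since such fields are relatively algebraically closed in $k(b)(\xi)$.

Put $\Delta_\ell=\prod_{1\le i\le\ell}I(N+i)^{\lfloor\ell/i\rfloor}$. As formal products, $\Delta_i\Delta_l$ divides $\Delta_{i+l}$, and $I(N+\ell)\Delta_{\ell-1}$ divides $\Delta_\ell$. By induction, $\zeta_\ell$ is a combination of monomials of degree $O(\ell)$ in $b,\xi$, divided by subproducts of $\Delta_\ell$. Let $\sigma$ be a polynomial of degree at most $\ell$ in $z$. After multiplication by $\Delta_{C\ell}$, its coefficients up to order $\ell$ are thus polynomials of degree $O(\ell\log\ell)$ in $b,\xi$.

Consider the leading coefficients of a fixed order $i\le\ell$. Multiplied by $\Delta_{C\ell}$, they form a $k$-space of polynomials of that degree in the generators of $\kappa_1$. Their ratios lie in $\mathfrak r$. Such a space has dimension $O((\ell\log\ell)^{d-2})$. To see this, take a flag valuation $\kappa_1^*\to\mathbb Z^{\operatorname{trdeg}\kappa_1}$. The dimension of the space equals the number of its values. These have size $O(\ell\log\ell)$ and lie in one coset of the value group of $\mathfrak r$, whose rank is at most $d-2$.

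Thus $w(\sigma)\ge\ell$ imposes $O(\ell^{d-1}\log^d\ell)$ linear conditions. Polynomials of degree at most $m$ in $z$ span a space of dimension at least $m^d/d!$. For any $\Lambda\ge1$ and large $m$, one of them, $\sigma\neq0$, therefore has $w(\sigma)\ge\Lambda m$. By (1),
$$\Lambda m\ \nu\{v':v'(\sigma)\ge\Lambda m\}\le m\int\psi_z\,d\nu.$$
Letting $\Lambda\to\infty$ proves the assertion. ∎

**2.1.2. Corollary.** *At almost every $v$, the function $\eta$ has at most a simple pole, and its residue $\rho(v)$ is an integer with $\rho(v)\ge\mathrm{ord}_v\theta$. Hence $\rho^-$ is integrable and*
$$\deg P\le\int\rho\,d\nu.$$

*Proof.* Let $m\le\mathrm{ord}_v\theta$ be an integer. Then $\theta=u^m\sum a\,dz_1\wedge\dots\wedge dz_q$, with finitely many $a,z_i\in O_v$. Choose $w$ so that these elements lie in $O_w$, that $w(u)=1$, and that $\eta$ has the same principal part at $w$ as at $v$. Since $P_w$ is saturated in $M_w$, we get $\mathrm{ord}_w\theta\ge m$.

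For large $j$, the ring $O_w\cap K_j$ is the local ring of a divisor on a smooth variety. By Lemma 1.1.2, $P_w$ is finitely generated. So $\theta=u^\rho\theta'$, where $\rho=\mathrm{ord}_w\theta<\infty$ and $\theta'$ generates $\det P_w$. As $P_w$ is $\partial$-stable, $\eta-\rho\,\partial u/u$ lies in $O_w$. ∎

### 2.2. The product formula

Let $X$ be defined over $k$. Let $\mathbb P$ be a stationary law whose curves are almost surely nonconstant and contained in no hypersurface defined over $k$.

There are countably many differential relations over $k$ among the functions $x\circ f$, $x\in k(X)$. By ergodicity each has probability $0$ or $1$. So these functions generate, for almost every $f$, a copy of one differential field $K\supset k(X)$.

Let $V$ be the set of pairs $(f,a)$, with $a$ in the half-open unit square, such that some element of $K^*$ has a zero at $a$. Let $\nu$ be the product of $\mathbb P$ and counting measure. The place attached to $(f,a)$ is Laurent expansion at $a$. By Wiener's ergodic theorem, an integral against $\nu$ is almost surely the limit of $(\pi r^2)^{-1}\sum_{|a|<r}$, provided that the integrand depends only on $f(a+\cdot)$ and has integrable negative part.

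**2.2.1. Lemma.** *Formula (1) holds. If $\sigma\ne0$ is a rational section of a line bundle $L$, both defined over $k$, then almost surely*
$$T_L(r)=\frac{\pi r^2}2\int\mathrm{ord}_a(\sigma\circ f)\,d\nu+o(r^2).$$

*Proof.* The ergodic theorem gives $T(r)=O(r^2)$. So all $x\in K$ have characteristic $O(r^2)$, and $v(x)$ is integrable for $x\ne0$.

By the First Main Theorem, the functions $R^{-2}\log|x(Rz)|$ are bounded in $L^1_{\rm loc}$, and their Laplacians have locally bounded mass. They are therefore relatively compact in $L^1_{\rm loc}$. By the ergodic theorem they tend to $0$ locally in measure. Hence their Laplacians tend to $0$, which is (1).

The same argument for $\log\|\sigma\circ f\|$, with the Lelong–Poincaré formula, gives the second assertion. ∎

### 2.3. Vanishing of the mean residue

The positive residues need not have a finite mean a priori. This is the only point where tameness enters for a stationary law. We write $\mathbb D_s$ for the disc $|z|<s$.

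**2.3.1. Lemma.** *Let $\eta$ be meromorphic on $\mathbb C$, with simple poles and real residues $\rho(a)$. Suppose that $g_R(z)=\eta(Rz)/R$ tends to $0$ locally in measure, and that $\sum_{|a|<R}\rho^-(a)=O(R^2)$. Suppose also that one of the following holds:*

*(i) $\eta$ satisfies (T);*

*(ii) $\eta$ has finite order and $\sum_{|a|<R}\rho^+(a)=O(R^2)$.*

*Then $\sum\rho(a)\chi(a/R)=o(R^2)$ for every $\chi\in C_c^\infty(\mathbb D_{1/2})$.*

*Proof.* Write $g=g_R$. We have $\bar\partial g=\pi R^{-2}\sum\rho(a)\delta_{a/R}$. It suffices to bound $g$ in $L^\alpha(\mathbb D_{1/2})$ for some $\alpha>1$, since then $g\to0$ in $L^1(\mathbb D_{1/2})$.

(i) Put $I(s)=\int_{\mathbb D_s}|g|<\infty$. For $\frac12\le s<s'\le2$, take a cutoff $0\le\phi\le1$, equal to one on $\mathbb D_s$ and supported in $\mathbb D_{s'}$, with gradient $O(1/(s'-s))$. The real measure $\phi\,\bar\partial g$ has bounded negative part, and its integral is $-\int g\,\bar\partial\phi$. So $\bar\partial(\phi g)$ has mass at most $C(I(s')+1)/(s'-s)$. As $\phi g$ is its Cauchy transform,
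$$\|g\|_{L^\alpha(\mathbb D_s)}\le C_\alpha\frac{I(s')+1}{s'-s}\qquad(1<\alpha<2). \tag{5}$$

Since $p>2$, we can choose $\alpha$ with $\beta=p(1-1/\alpha)>1$. Suppose that $I(s)$ is large. The subset of $\mathbb D_s$ where $|g|>I(s)/8\pi$ carries at least half of $I(s)$. By (T) its area is at most $C(\log I(s))^{-p}$. Hölder's inequality and (5) give
$$I(s)\le C(\log I(s))^{-\beta}\frac{I(s')}{s'-s}.$$
So $I$ at least doubles when $s$ increases by $2C(\log I(s))^{-\beta}$. Starting from $s=1$, these steps have total length at most
$$2C\sum_{j\ge0}(\log I(1)+j\log2)^{-\beta}.$$
If $I(1)$ exceeds a constant independent of $R$, this length is less than one, and $I(2)=\infty$. Hence $I(1)$ is bounded, and (5) concludes.

(ii) On $\mathbb D_4$ write $g=g_0+h$, where $g_0$ is the Cauchy transform of $\bar\partial g|_{\mathbb D_4}$. Then $g_0$ is bounded in $L^{3/2}(\mathbb D_4)$, and $h$ is holomorphic. Put $m(R)=\int_{\mathbb D_1}\log^+|g_R|$. The mean value inequality gives
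$$\sup_{\mathbb D_1}\log^+|h|\le C(1+m(4R)).$$
The set $\{|g|>1\}\cap\mathbb D_1$ has area $o(1)$. Hence $m(R)\le o(1)(1+m(4R))$. Since $m$ grows at most polynomially, iteration shows that $m$ is bounded. So $h$ is bounded on $\mathbb D_1$. ∎

**2.3.2. Theorem.** *In the situation of 2.2, let $P\subset\Omega$ be finite dimensional and $\partial$-stable. If $\eta$ almost surely satisfies (T), or if $\rho$ is $\nu$-integrable, then $\deg P\le0$.*

*Proof.* A $\nu$-null set of places almost surely occurs at no point of $\mathbb C$. So Corollary 2.1.2 and the ergodic theorem show that Lemma 2.3.1 applies for almost every $f$. Take $\chi\ge0$ nonzero, radial and nonincreasing. The ergodic theorem then gives $\int\rho\,d\nu=0$. We conclude by Corollary 2.1.2. ∎

### 2.4. Leaves of a foliation by curves

Suppose now that almost every curve is tangent to a foliation generated by a derivation $\xi$ of $F=k(X)$. Then $\partial|_F=g\xi$ with $g\in K^*$.

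Let $N\subset\Omega_{F/k}$ be the kernel of $\xi$. On $N$ we have $\partial=g\mathcal L_\xi$, so $P=K\otimes_FN$ is $\partial$-stable. Choose a generator $\theta$ of $\det N$, and write $\mathcal L_\xi\theta=h\theta$ with $h\in F$. Then $\eta=gh$.

**2.4.1. Lemma.** *The residue $\rho$ of $\eta$ is $\nu$-integrable.*

*Proof.* Choose an affine open set $\operatorname{Spec}k[y_1,\dots,y_l]\subset X$ on which $h$ and $\xi$ are regular and $\xi$ has no zero. If all the $y_i$ lie in $O_v$, then so do $g$ and $h$, and $\rho(v)=0$. So it suffices to show, for each $y=y_i$, that $\rho(v)/v(y)$ takes finitely many values on $\{v(y)<0\}$, up to a null set. We may assume that this set is nonempty, so that $\xi y\ne0$.

Put
$$\delta=\frac y{\xi y}\,\xi=\frac y{\partial y}\,\partial,\qquad\mu=\frac{yh}{\xi y}=\frac y{\partial y}\,\eta\in F.$$
By Lemma 2.1.1 we may replace $v$ by a place $w$, divisorial on a field containing $F$, with the same order of $y$ and the same principal part of $\eta$. Then $w|_F$ is divisorial. Let $(O,\mathfrak m)$ be its ring. Modulo $\mathfrak m$ we have
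$$\delta x/x\equiv w(x)/w(y)\quad(x\in F^*),\qquad\mu\equiv\rho/w(y).$$

Let $M$ be the finitely generated $O$-module spanned by the forms $dx/x$. The congruences show that $\delta O\subset\mathfrak m$, that $\mathcal L_\delta M\subset\mathfrak mM$, and that $d\mu\in\mathfrak mM$. They also show that $\mathcal L_\delta$ acts on $\mathfrak m^jM/\mathfrak m^{j+1}M$ as the scalar $j\gamma$, for a rational number $\gamma\ne0$.

We may assume $d\mu\ne0$. Let
$$\Lambda=\sum_{i\ge0}O\,d(\delta^i\mu)\subset\mathfrak mM.$$
Its rank $s$ does not depend on $w$. The operator $\mathcal L_\delta$ induces a linear endomorphism of $\Lambda/\mathfrak m\Lambda$ with cyclic vector $d\mu$. Filtering by the $\Lambda\cap\mathfrak m^jM$, we see that its eigenvalues are of the form $j\gamma$ with $j\ge1$. So it is invertible. By Nakayama's lemma, $d(\delta\mu),\dots,d(\delta^s\mu)$ is a basis of $\Lambda$, and
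$$d\mu=\sum_{i=1}^sb_i\,d(\delta^i\mu),\qquad b_i\in O.$$
The elements $b_i\in F$ are uniquely determined, hence independent of $w$.

Take a smooth projective model of $F$ on which $\mu$, the $\delta^i\mu$ and the $b_i$ are morphisms to $\mathbb P^1$. Let $\Sigma$ be the locus where they are all finite and $\delta\mu=\dots=\delta^s\mu=0$. The centre of $w$ lies in $\Sigma$. The last identity shows that $\mu$ is constant on each of the finitely many components of $\Sigma$. So $\rho/w(y)$ takes finitely many values. ∎

**2.4.2. Corollary.** *We have $\deg(K\,dF)\le0$.*

*Proof.* Theorem 2.3.2 gives $\deg P\le0$. Contraction with $\partial$ is an integral bijection from $K\,dF/P$ onto the line $(K,O_v)$, which has degree $0$. ∎

## 3. Proof of the Main Theorem

We prove the Theorem on leaves at the same time. Choose $k$ so that $X$, the components of $D$, the inclusion $L\subset\Omega^q_X(\log D)$ and, if present, $\mathcal F$ are defined over $k$.

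*Stationary laws.* Let $\mathbb P$ be as in 2.2. Suppose that all elements of $K$ almost surely satisfy (T). By Theorems 2.3.2 and 1.4.1, every finite dimensional subspace of $\Omega$ has nonpositive degree.

A rational section $\sigma\ne0$ of $L$ gives a nonzero element $\omega$ of $\Lambda^q(K\,dk(X))$. By Theorem 1.1.1,
$$\int\mathrm{ord}_v\,\omega\,d\nu\le0.$$
For leaves and $L=K_X+D$, this inequality is Corollary 2.4.2, and (T) is not needed.

For every $x\in K^*$ we have $dx/x\in\mathbb Z\,du/u+M_v$. A wedge product contains $du/u$ at most once. So a local logarithmic $q$-form has order at least $-1$, and at least $0$ when $f(a)\notin D$. It follows that
$$\int\mathrm{ord}_a(\sigma\circ f)\,d\nu\le\nu\{f(a)\in D\}.$$
Let $\tau_L(\mathbb P)$ be the mean density of $f^*c_1(L)$, and $n_D(\mathbb P)$ the mean number of points of $f^{-1}(D)$ per unit area. By Lemma 2.2.1 we have proved
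$$\tau_L(\mathbb P)\le n_D(\mathbb P). \tag{6}$$
Almost surely $T(r)$ is asymptotic to a positive multiple of $r^2$. So the ergodic theorem gives (c), as well as the stationary part of the Theorem on leaves.

*Brody curves.* Let $f$ be Brody. The closure $\mathcal K$ of its translates is compact. From any sequence of radii tending to infinity, extract one along which the probability measures
$$\mathbb P_r=\frac2{\pi r^2}\int\log^+\frac r{|z|}\ \delta_{f(z+\cdot)}\,dA(z)$$
converge on $\mathcal K$. The limit $\mathbb P$ is translation invariant, and $2T_L(r)/\pi r^2\to\tau_L(\mathbb P)$.

Suppose first that $f$ is Zariski dense and tame. Let $\Pi$ be a global polynomial jet differential over $k$, not necessarily homogeneous, with values in a very ample bundle. Its norm along the curves of $\mathcal K$ is bounded. If $\Pi(f)\equiv0$, then $\Pi$ vanishes on $\mathcal K$. Otherwise, apply (T) to the functions $(\sigma_i/\Pi)(f)$, where the sections $\sigma_i$ generate the bundle. Passing to the limit gives
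$$\int\big|\log\|\Pi(g)(0)\|\big|^p\,d\mathbb P(g)<\infty$$
for some $p>2$.

Every element of the differential field of $f$ over $k$ is a ratio of two such differentials, and there are countably many of them. So almost every ergodic component of $\mathbb P$ has the same field $K$ as $f$, and its elements almost surely satisfy (T). Thus (6) holds for these components, and hence for $\mathbb P$.

Suppose instead that $f$ is diffuse and tangent to $\mathcal F$. All curves of $\mathcal K$ are then tangent to $\mathcal F$ outside its singular set, and $\mathbb P$-almost none lies in a hypersurface defined over $k$. Again (6) holds for almost every ergodic component, trivially so for the constant ones.

In both cases, let $\chi\ge0$ be continuous, with compact support and integral one. By Hurwitz' theorem, the function
$$g\longmapsto\sum_{g(a)\in D}\chi(a)$$
is lower semicontinuous at every $g$ not contained in $D$, hence $\mathbb P$-almost everywhere. Its integral against $\mathbb P_r$ is $2\overline N_D(r)/\pi r^2+o(1)$, because $f^{-1}(D)$ has $O(r^2)$ points in $\mathbb D_r$. Therefore
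$$n_D(\mathbb P)\le\liminf\frac{2\overline N_D(r)}{\pi r^2}.$$
As the initial sequence was arbitrary, $T_L(r)\le\overline N_D(r)+o(r^2)$. This finishes the proof of the Theorem on leaves.

In the tame case, take $\Pi=\sigma_0\,d\sigma_1-\sigma_1\,d\sigma_0$ with independent sections $\sigma_0,\sigma_1$. Condition (T) shows that $\|f'\|$ is bounded below on half of every large disc $\mathbb D_r$. So $T(r)\asymp r^2$, and (b) follows.

*Uniformly recurrent curves.* Such a curve is Brody, and we check that it is tame. Write $x\in\mathbb C\langle f\rangle$ as $(\Pi_1/\Pi_2)(f)$, with $\Pi_2(f)\not\equiv0$. The curves $g\in\mathcal K$ with $\Pi_2(g)\equiv0$ form a proper closed invariant set, which is empty by minimality.

The functions $\log\|\Pi_2(g)\|$, $g\in\mathcal K$, are uniformly bounded above, and their Laplacians are uniformly bounded below. By compactness of $\mathcal K$, no sequence of them tends to $-\infty$ locally uniformly. Hence they are bounded in $L^3(\mathbb D_1)$. Since $\|\Pi_1(f)\|$ is bounded, (T) holds with $p=3$. Thus (a) follows from (b). ∎
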